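\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Near-perfect matchings in Steiner systems and designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A matching in a design is a set of pairwise disjoint blocks. Brouwer conjectured in 1981 that every Steiner triple system has a matching missing at most four points, and Montgomery proved this for all large systems. For Steiner systems of strength $t\ge3$ on $n$ points, the known bounds leave a power of $n$ uncovered.

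We prove that if $t<k<2t$ and $n$ is large, then every $t$-$(n,k,\lambda)$ design has a matching missing at most $3k-2t$ points. Such a design therefore has $\lfloor n/k\rfloor-1$ disjoint blocks, and it has $\lfloor n/k\rfloor$ of them whenever the remainder of $n$ modulo $k$ exceeds $2(k-t)$. The main tool is a lattice-based absorbing lemma for sparse hypergraphs, with index vectors of logarithmic dimension. The case of triple systems gives a short new proof of Montgomery's theorem on Brouwer's conjecture.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{$k$-graph} is a hypergraph whose edges all have $k$ vertices, and a \emph{matching} is a set of pairwise disjoint edges. A \emph{$t$-$(n,k,\lambda)$ design} is a $k$-graph on $n$ vertices, possibly with repeated edges, in which every set of $t$ vertices lies in exactly $\lambda\ge1$ edges. The number $t$ is its \emph{strength}. When $\lambda=1$ the design is a \emph{Steiner system} $S(t,k,n)$. By a theorem of Keevash~\cite{Kee} (see also~\cite{GKLO}), these systems exist for all large $n$ that satisfy the obvious divisibility conditions.

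Design theorists call a matching a partial parallel class, and it is an old problem to determine how large a partial parallel class every design must contain. Here we solve this problem to within one edge for all large designs with $k<2t$.

\subsection{Matchings in Steiner triple systems}
Most work has concerned the systems $S(2,3,n)$, where it has been guided by the following conjecture.

\begin{conjecture}[Brouwer~\cite{Bro}]\label{conj}
Every Steiner triple system has a matching that covers all but at most four vertices.
\end{conjecture}

The number four cannot be lowered, by constructions of Wilson and of Bryant and Horsley~\cite{BH1}. There are also infinitely many triple systems with $3\mid n$ and no perfect matching~\cite{BH2}. Brouwer~\cite{Bro} found matchings missing $O(n^{2/3})$ vertices. Alon, Kim and Spencer~\cite{AKS} improved this to $O(n^{1/2}\log^{3/2}n)$, and Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{KPSY} to $O(\log n/\log\log n)$. Finally Montgomery~\cite{Mon} proved Conjecture~\ref{conj} for large $n$, as part of his work on transversals in Latin squares.

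\subsection{Matchings in designs of higher strength}
The study of larger $t$ goes back to Lindner and Phelps~\cite{LP}, who found $(n-t+1)/(t+2)$ disjoint edges in every large $S(t,t+1,n)$. A design of strength at least two is regular and has small codegrees, so the R\"odl nibble gives a matching missing $o(n)$ vertices. Strong quantitative forms of the nibble are due to Vu~\cite{Vu}, to Kang, K\"uhn, Methuku and Osthus~\cite{KKMO} and to Gould and Kelly~\cite{GK}. In a Steiner system all of them leave a power of $n$ uncovered, and we know of no published bound of the form $n^{o(1)}$ for any $k>t\ge3$. The analogue of Conjecture~\ref{conj} asks for much more.

\begin{problem}\label{prob}
Given $t$ and $k$, does every $S(t,k,n)$ have a matching that covers all but a bounded number of vertices?
\end{problem}

Our main result answers Problem~\ref{prob} positively whenever $k<2t$. It holds for every $\lambda$, and it allows a set of vertices to be deleted in advance.

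\begin{theorem}\label{main}
Let $2\le t<k<2t$. There is an $n_0=n_0(k)$ such that the following holds for all $n\ge n_0$ and $\lambda\ge1$. If $H$ is a $t$-$(n,k,\lambda)$ design and $D$ is a set of at most $n/\log^{11}n$ vertices, then $H-D$ has a matching that covers all but at most $3k-2t$ of its vertices.
\end{theorem}

Note that $3k-2t=k+2(k-t)<2k$. The number of vertices of $H$ missed by a matching is congruent to $n$ modulo $k$, so we obtain the following.

\begin{corollary}\label{cor}
Let $2\le t<k<2t$ and let $n$ be large. Every $t$-$(n,k,\lambda)$ design has a matching with $\lfloor n/k\rfloor-1$ edges. If the remainder of $n$ modulo $k$ exceeds $2(k-t)$, then it has a matching with $\lfloor n/k\rfloor$ edges.
\end{corollary}

For example, every large Steiner quadruple system $S(3,4,n)$ has a matching missing at most six vertices, and at most four if $4\mid n$. In every large $S(5,6,n)$ with $n\equiv4\pmod 6$, a largest matching misses exactly four. The order of a triple system is $0$ or $1$ modulo $3$, so the case of $S(2,3,n)$ is Montgomery's theorem on Conjecture~\ref{conj}. Our proof does not use that theorem.

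\subsection{A general tool for near-perfect matchings}
We deduce Theorem~\ref{main} from Theorem~\ref{gen}, which applies to any $k$-graph that approximately carries a $t$-wise independent distribution. The proof uses the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS} in the lattice-based form of Han~\cite{Han} and Han and Treglown~\cite{HT}. In that form, whether a set can be absorbed is decided by an integer index vector, and a stock of edges is kept for realising integer combinations of such vectors.

In a dense hypergraph the index vector records intersections with boundedly many classes of interchangeable vertices. In a Steiner system no two vertices need be interchangeable, as the zero-sum triples in $\mathbb F_2^r\setminus\{0\}$ show. We instead construct $O(\log n)$ classes of interchangeable \emph{tuples}, and express almost every vertex in terms of them.

Several other ingredients have precedents. Interchangeable classes, and the reduction of a leftover set to a few vertices, are central in~\cite{Mon}, which is the closest earlier work. Absorbers for sets of prescribed sum in a given group were built by M\"uyesser and Pokrovskiy~\cite{MP}. We find small absorbers using a weighted version of a Cauchy--Schwarz argument of Janzer~\cite{Jan}, and we combine them along a sparse template, as in the distributive absorption of Montgomery~\cite{MonTrees}. Our mixing estimate adapts the second moment argument of Erd\H os and R\'enyi~\cite{ER} for random subset sums.

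Section~\ref{secgen} states Theorem~\ref{gen} and outlines its proof. Sections~\ref{sectools} and~\ref{sectokens} prepare for the absorbing lemma, which is proved in Section~\ref{secabs}. Theorems~\ref{gen} and~\ref{main} are proved in Sections~\ref{secproof} and~\ref{secmain}.

\section{The general theorem}\label{secgen}

\subsection{Notation}
From now on $2\le t<k<2t$ are fixed and $H$ is a $k$-graph on a set $V$ of $n$ vertices, where $n$ is large. We put
\[
d:=k-t\qquad\text{and}\qquad L:=\log n,
\]
so that $1\le d\le t-1$. Logarithms are natural, and all implicit constants depend only on $k$.

A tuple with distinct entries is identified with its set of entries. In particular, a $k$-tuple \emph{is an edge} if its entries are distinct and form an edge of $H$. A set $S\subseteq V$ is \emph{matchable} if it is a disjoint union of edges. An \emph{absorber} for $S$ is a set $Y\subseteq V\setminus S$ such that $Y$ and $Y\cup S$ are both matchable. For a map $\phi$ from vertices to $\Z^m$ we write $\phi(S):=\sum_{v\in S}\phi(v)$.

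\subsection{Balanced hypergraphs}
We call $H$ \emph{$(t,\eta)$-balanced} if there is a probability distribution $\nu$ on $V^k$ such that
\begin{itemize}
\item $\nu$ is invariant under permutations of the coordinates;
\item any $t$ coordinates are independent and uniform on $V$;
\item for every $v\in V$, conditional on the first coordinate being $v$, the tuple is an edge with probability at least $1-\eta$.
\end{itemize}

\subsection{Statement of the general theorem}

\begin{theorem}\label{gen}
Let $2\le t<k<2t$ and let $n$ be sufficiently large. Every $(t,L^{-10})$-balanced $k$-graph on $n$ vertices has a matching that covers all but at most $k+2d$ vertices.
\end{theorem}

We outline the proof. The absorbing lemma (Lemma~\ref{abs}) gives almost every vertex $v$ an index vector $\phi(v)\in\Z^m$, where $m=O(L)$. It also provides a set that can absorb any subset of a prescribed reservoir, as long as that subset has the right index vector. The coordinates correspond to $m$ classes of tuples, called tokens. Each vertex $v$ has a small gadget, and using the gadget to cover $v$ changes the numbers of tokens left over by $\phi(v)$. Each class has a bank, which can cover any fixed number of its tokens.

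After the nibble we are left with a small set $U$ inside the reservoir, whose index vector we do not control. Using $k<2t$, we find a set of at most $k+2d$ vertices whose index vector differs from $\phi(U)$ by a short signed sum of vectors $\phi(e)$ of edges. This set will stay uncovered. Because $m$ is small, a small stock of edges chosen in advance can cancel any such signed sum, and everything else is then absorbed.

In Sections~\ref{sectools}--\ref{secproof} we assume that $H$ is $(t,L^{-10})$-balanced, and we fix a corresponding distribution $\nu$.

\section{Useful tools}\label{sectools}

We use two published results. The first is a special case of the main theorem of Ehard, Glock and Joos~\cite{EGJ}, applied with a constant weight function.

\begin{theorem}[\cite{EGJ}]\label{nibble}
For every $k\ge2$ there is an $\eps_0>0$ such that the following holds for large $\Delta$. Suppose that a $k$-graph has $N$ edges, where $\Delta^{3/2}\le N\le\Delta^4$, that every vertex lies in at most $\Delta$ edges, and that every pair lies in at most $\Delta^{1/2}$ edges. Then it has a matching with at least $(1-\Delta^{-\eps_0})N/\Delta$ edges.
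\end{theorem}

The second is the existence of superconcentrators of linear size.

\begin{theorem}[Valiant~\cite{Val}, Pippenger~\cite{Pip}]\label{super}
For every $N\ge1$ there is an acyclic digraph with $O(N)$ nodes and arcs, with $N$ sources and $N$ other nodes as sinks, in which, for every $c\le N$, any $c$ sources are joined to any $c$ sinks by $c$ disjoint directed paths.
\end{theorem}

\subsection{Almost perfect matchings}
The number of vertices missed in the next lemma can be far smaller than the number deleted. We achieve this by correcting the degrees before applying the nibble, a simple case of the regularity boosting of~\cite{GKLO}.

\begin{lemma}\label{almost}
There is an $\eps=\eps(k)\in(0,1)$ such that, whenever $V'\subseteq V$ and $|V\setminus V'|\le n/(4k^2)$, the $k$-graph $H[V']$ has a matching covering all but at most $n^{1-\eps}$ of its vertices.
\end{lemma}

\begin{proof}
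For an edge $e\subseteq V'$, let $w(e)$ be $n/k$ times the $\nu$-probability that the tuple is an ordering of $e$. For $u,v\in V'$ let $M_{uv}$ be the total weight of the edges containing $\{u,v\}$. Then $M_{uu}$ is the probability that the tuple is an edge inside $V'$, given that its first coordinate is $u$. Hence $1-1/(4k)\le M_{uu}\le1$. For $u\ne v$ we have $M_{uv}\le\kappa:=(k-1)/n$, and row $u$ of $M$ has sum $kM_{uu}$.

Let $J$ be the all-ones matrix on $V'$. It follows that $I+\kappa J-M$ has non-negative entries and row sums at most $1/4$. The matrix
\[
(I+\kappa J)^{-1}=I-\frac{\kappa}{1+\kappa|V'|}J
\]
has $\ell^\infty$ operator norm at most $2$. So $M$ is invertible and $M^{-1}$ has norm at most $4$. Let $x$ solve $(Mx)_u=1-M_{uu}$ for all $u$. Then $\|x\|_\infty\le1/k$, so the weights
\[
w'(e):=w(e)\Big(1+\sum_{v\in e}x_v\Big)
\]
satisfy $0\le w'(e)\le2w(e)\le2\kappa$. They sum to exactly $1$ at each vertex of $V'$.

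Keep each edge $e$ independently with probability $\sqrt n\,w'(e)$. By Chernoff's bound, with high probability all degrees are $\sqrt n\pm n^{1/3}$ and every pair lies in at most $L$ edges. Now apply Theorem~\ref{nibble} with $\Delta=\sqrt n+n^{1/3}$.
\end{proof}

\subsection{Flips and procedures}
Let $s\le t$ and $g\in V^s$. To \emph{flip} $g$ is to sample $g'\in V^{k-s}$ so that $(g,g')$ has the distribution $\nu$ conditioned on its first $s$ coordinates being $g$. We call $g'$ the \emph{output} and $(g,g')$ the \emph{tuple of the flip}. Different flips use independent randomness. The following is immediate from $t$-wise independence.

\begin{observation}\label{obs}
Suppose that $r$ entries of $g$ are fixed, where $0\le r\le t-1$, and the others are independent and uniform. Then the tuple of the flip has the distribution $\nu$ conditioned on those $r$ coordinates. In particular, any $t-r$ of its other coordinates are independent and uniform.
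\end{observation}

A \emph{procedure} acts on a collection of \emph{slots}, each of which has a sign and holds a vertex. It consists of a prescribed sequence of steps. A step takes $s$ specified slots of the same sign, where $d\le s\le t$, and flips their contents. It deletes these slots and stores the output in $k-s$ new slots of the opposite sign. Since $d\le k-s\le t$, undoing the steps in reverse order is again a procedure, the \emph{reverse}.

A \emph{run} records the contents of all slots that ever exist. It is \emph{stationary} if the initial contents are independent and uniform. By Observation~\ref{obs}, the contents are then independent and uniform after each step, and the tuple of each flip has distribution $\nu$. If there are $b$ initial slots, then a stationary run with tuples $e_i$ and input sizes $s_i$ has probability $n^{-b}\prod_i n^{s_i}\nu(e_i)$. There are $b+\sum_i(k-2s_i)$ final slots, so this formula shows that a stationary run, read backwards, is a stationary run of the reverse procedure.

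A run is \emph{proper} if all its slots hold different vertices and the tuple of every flip is an edge. A \emph{negation} is a procedure whose initial slots all have one sign and whose final slots all have the other.

\begin{lemma}\label{negabs}
Consider a proper run of a negation, with initial contents $T$ and final contents $X$. The vertices in the other slots form an absorber for $T\cup X$.
\end{lemma}

\begin{proof}
Say the initial slots are positive. Every positive slot is deleted by exactly one flip of positive slots, and every negative slot is created by exactly one such flip. So the tuples of these flips partition all the vertices of the run. Likewise, the tuples of the flips of negative slots partition the vertices of the run outside $T\cup X$.
\end{proof}

A procedure is \emph{fresh} if
\begin{enumerate}[(F1)]
\item for any fixed initial contents, each created slot holds a uniform vertex;
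\item in a stationary run, any two created slots have independent contents.
\end{enumerate}
By (F1), a slot created by a fresh procedure is independent of everything that happened before that procedure began. Hence a concatenation of fresh procedures is fresh. It also follows that all slots of a stationary run are pairwise independent. So, for a fresh procedure with at most $j$ slots in total,
\begin{equation}\label{improper}
\mathbb P(\text{a stationary run is not proper})=O(j^2/n+jL^{-10}).
\end{equation}
By Observation~\ref{obs}, a single step with $s\le t-1$ is fresh. A step with $s=t$ need not be, since in a Steiner system $t$ vertices determine their edge. The next lemma gets round this.

\begin{lemma}\label{negation}
For each $b\in\{2t^2-1,2t^2\}$ there is a negation $\cN_b$ with $b$ initial slots and $O(1)$ steps such that both $\cN_b$ and its reverse are fresh.
\end{lemma}

\begin{proof}
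A \emph{shuffle} acts on $td$ slots of the same sign. It splits them into $t$ groups of size $d$ and flips each group, writing the outputs as the rows of a $t\times t$ array. It then flips each column, which produces $td$ slots of the original sign. The reverse of a shuffle is a shuffle.

A shuffle is fresh. Indeed, for any input the rows are independent, and each entry of the array is uniform because $d\le t-1$. Each column is therefore uniform on $V^t$, and (F1) follows. In a stationary run all $t^2$ entries are independent. The tuples of the column flips are then independent with distribution $\nu$, which gives (F2).

A \emph{guarded flip} is a shuffle followed by a step that uses exactly one slot produced by the shuffle, its other slots being untouched by the shuffle. This too is fresh. For fixed initial contents, the last flip has one uniform entry and at most $t-1$ fixed entries, so Observation~\ref{obs} gives (F1). In a stationary run, condition on the whole shuffle. The last flip then has one fixed entry and its other entries are independent and uniform. So each of its outputs is independent of the shuffle. These outputs are also pairwise independent, since the tuple of the flip has distribution $\nu$. This gives (F2).

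Write $b=ut+u'(t-1)$, where $(u,u')$ is $(t,t+1)$ or $(t+1,t)$. Start with $b$ positive slots. First perform $u$ guarded flips on positive slots, each with $s=t$. At least $t+u'(t-1)\ge t+td$ positive slots are present before each of them, so this is possible. It leaves $u'(t-1)$ positive slots and $ud\ge td$ negative ones. Then do the following $u'$ times: flip $t-1$ positive slots, and shuffle one of the $d+1$ new slots together with $td-1$ older negative slots.

This defines a negation, which is a concatenation of fresh procedures. Its reverse consists of $u'$ guarded flips with $s=d+1$, followed by $u$ repetitions of a step with $s=d$ and a shuffle. So the reverse is fresh as well.
\end{proof}

\section{Tokens and banks}\label{sectokens}

\subsection{Linked pairs}
Two tuples $T$ and $X$ are \emph{linked} if all their entries are distinct and, for every $W\subseteq V$ with $|W|\le n/L^{20}$, there is an absorber for $T\cup X$ that has at most $L^2$ vertices and avoids $W$. Lemma~\ref{negabs} gives one absorber for the two ends of a run. We now show that the ends are usually linked. Inequality~\eqref{CS} below is a weighted form of an estimate of Janzer~\cite{Jan}.

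\begin{lemma}\label{linked}
Let $\cN$ be a negation with $O(1)$ steps such that $\cN$ and its reverse are fresh. Then the initial and final contents of a stationary run of $\cN$ are linked with probability at least $1-L^{-8}$.
\end{lemma}

\begin{proof}
Call a run $\omega$ of $\cN$ or of its reverse \emph{bad} if it is proper and its ends are not linked. For each bad $\omega$ fix a set $W(\omega)$ of at most $n/L^{20}$ vertices which witnesses this, using the same set for $\omega$ read backwards. Let $Z(\omega)$ consist of $W(\omega)$ and the vertices of $\omega$. Let $\rho$ be the probability that a stationary run is bad. By~\eqref{improper} it suffices to prove $\rho<L^{-8}/2$, so suppose otherwise.

Let $\Omega$ be the disjoint union of the set of possible initial contents and the set of possible final contents. Let $\pi$ give each of the two sets mass $1/2$, spread uniformly. From a point of the first set we run $\cN$, and from a point of the second we run its reverse. Let $Q(u,u')$ be the probability that the run from $u$ is bad and ends at $u'$. Then $Q$ is substochastic and reversible with respect to $\pi$, and $\langle 1,Q1\rangle_\pi=\rho$. So its eigenvalues are real and the largest is at least $\rho$. Put $\ell:=\lceil L\rceil$ and $\tau_j:=\tr Q^{2j}$. By H\"older's inequality and $\tau_\ell\ge\rho^{2\ell}$,
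\begin{equation}\label{holder}
\tau_{\ell-1}\le|\Omega|^{1/\ell}\tau_\ell^{1-1/\ell}=O(\rho^{-2}\tau_\ell).
\end{equation}

A \emph{circuit} is a sequence of bad runs $\omega_1,\dots,\omega_{2\ell}$, where $\omega_i$ goes from $u_{i-1}$ to $u_i$ and $u_{2\ell}=u_0$. Its weight is $\prod_i\mathbb P(\omega_i\mid u_{i-1})$. Weights are invariant under rotation and reversal, and their total is $\tau_\ell$. A circuit has a \emph{clash} if some slot of $\omega_1$, other than a final one, holds a vertex of $Z(\omega_2)\cup\dots\cup Z(\omega_{\ell+1})$. Let $\xi$ be the total weight of the circuits with a clash.

Write $p_j(u,u'):=Q^j(u,u')/\pi(u')$. This function is symmetric, and
\[
\tau_j=\sum_{u,u'}\pi(u)\pi(u')p_j(u,u')^2 .
\]
Let $\mathbf S[\,\cdot\,]$ denote summation over sequences of consecutive bad runs $\omega_1,\dots,\omega_{\ell+1}$ with weight $\pi(u_0)\prod_i\mathbb P(\omega_i\mid u_{i-1})$. Then $\xi=\mathbf S[1_{\rm clash}\,p_{\ell-1}(u_0,u_{\ell+1})]$, and the Cauchy--Schwarz inequality gives
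\[
\xi^2\le\mathbf S\big[1_{\rm clash}\,p_\ell(u_1,u_{\ell+1})\big]\cdot
\mathbf S\bigg[\frac{p_{\ell-1}(u_0,u_{\ell+1})^2}{p_\ell(u_1,u_{\ell+1})}\bigg].
\]
In the first factor, fix $\omega_2,\dots,\omega_{\ell+1}$ and read $\omega_1$ backwards as a run from $u_1$. By (F1), this run produces a clash with probability at most some $\theta=O(L^{-19})$. So the first factor is at most $\theta\tau_\ell$. The second is at most
\[
\sum_{u_0,u_1,u}\pi(u_0)Q(u_0,u_1)\pi(u)p_{\ell-1}(u_0,u)^2\le\tau_{\ell-1}.
\]
Together with~\eqref{holder} this yields
\begin{equation}\label{CS}
\xi\le\sqrt{\theta\tau_\ell\tau_{\ell-1}}=O(L^{-3/2}\tau_\ell).
\end{equation}

Hence $4\ell\xi<\tau_\ell$, and some circuit has no clash in any of its rotations or their reversals. In this circuit, for every $i$, each slot that does not belong to $\omega_i$ holds a vertex outside $Z(\omega_i)$. Each run is proper, so all slots of the circuit hold different vertices. Thus $\omega_2,\dots,\omega_{2\ell}$ together form a proper run from $u_1$ to $u_0$. It is a run of a negation because $2\ell-1$ is odd. By Lemma~\ref{negabs}, there is an absorber for $u_0\cup u_1$ with $O(L)$ vertices that avoids $W(\omega_1)$. This contradicts the choice of $W(\omega_1)$.
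\end{proof}

\subsection{Classes}
Let $b\in\{2t^2-1,2t^2\}$. A \emph{random class of size $b$} is a pair $\cC=(\alpha,\beta)$ of distributions, obtained as follows. Take a stationary run of $\cN_b$, from $x$ to $\bar x$ say. Then $\alpha$ is the distribution of the final contents of a new run of the reverse of $\cN_b$ from $\bar x$, and $\beta$ is that of a new run of $\cN_b$ from $x$. Samples from $\alpha$ are \emph{tokens} of the class, and samples from $\beta$ are \emph{cotokens}. Freshness and stationarity give two properties.
\begin{enumerate}[(C1)]
\item For every class, each entry of a random token or cotoken is uniform on $V$.
\item A random token of a random class is uniform on $V^b$.
\end{enumerate}

A token is \emph{typical} if it is linked to a random cotoken of its class with probability at least $0.9$. Typical cotokens are defined in the same way. A class is \emph{sound} if a random token and an independent random cotoken are linked with probability at least $0.99$. In a sound class, a random token or cotoken is typical with probability at least $0.9$.

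If $T$ and $X$ are sampled independently from a random class, then $T,\bar x,x,X$ are the successive contents in a stationary run of $\cN_b$, its reverse, and $\cN_b$ again. Lemma~\ref{linked} applies to this concatenation, and Markov's inequality gives the following.
\begin{enumerate}[(C1)]
\setcounter{enumi}{2}
\item A random class is sound, and a random token of it is typical, with probability $1-O(L^{-8})$.
\end{enumerate}

We call the set $Z$ in the next lemma a \emph{bank}.

\begin{lemma}\label{bank}
Let $\cT$ be a family of $N\le n/L^{25}$ disjoint typical tokens of a sound class. Let $0\le c\le N$ and $|W|\le n/L^{21}$. Then there is a set $Z$ of $O(NL^2)$ vertices, disjoint from $W$ and from the members of $\cT$, whose union with any $c$ members of $\cT$ is matchable.
\end{lemma}

\begin{proof}
Let $T$ be a typical token and $X$ a typical cotoken disjoint from it, and let $|W'|\le n/(2L^{20})$. We first find an absorber for $T\cup X$ with at most $4L^2$ vertices that avoids $W'$. Sample a token $T'$ and a cotoken $X'$ independently. By (C1), with probability at least $0.79-o(1)$ they avoid $W'\cup T\cup X$ and the pairs $(T,X')$, $(T',X)$ and $(T',X')$ are all linked. Choose absorbers for these three pairs that avoid each other and $W'\cup T\cup X\cup T'\cup X'$. Their union with $T'\cup X'$ is the required absorber.

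We may assume $N\ge1$. Take the digraph of Theorem~\ref{super} and delete all but $c$ of its sinks. Assign the members of $\cT$ to the sources. Assign to each inner node a new typical token, and to each inner node and each remaining sink a new typical cotoken. Write $T_z$ and $X_z$ for the token and cotoken of a node $z$. For each arc $zz'$ choose an absorber for $T_z\cup X_{z'}$, and for each inner node $z$ choose one for $T_z\cup X_z$. By (C1) and the first paragraph, all these sets can be chosen greedily to be disjoint from each other and from $W$, since they have $O(NL^2)$ vertices in total. Let $Z$ be their union, without the members of $\cT$.

Given $c$ sources, join them to the sinks by disjoint paths. Let the absorber of each arc $zz'$ of these paths cover $T_z\cup X_{z'}$, and let the absorber of each inner node $z$ off the paths cover $T_z\cup X_z$. Every other absorber is matchable on its own. This covers exactly $Z$ and the $c$ given tokens.
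\end{proof}

\section{The absorbing lemma}\label{secabs}

\begin{lemma}[Absorbing lemma]\label{abs}
There are an integer $m=O(L)$, a set $V_0\subseteq V$ with $|V_0|=(1-o(1))n$, a map $\phi:V_0\to\{-1,0,1\}^m$ and a graph $G$ on $V_0$ of maximum degree at most $L^4$ with the following property. Let $P$ be an independent set of $G$ with $|P|\le n/L^{30}$, and let $P_0\subseteq P$. Then there is a set $Z\subseteq V\setminus P$ with $|Z|\le n/L^{25}$ such that $Z\cup P'$ is matchable for every $P'\subseteq P$ with $\phi(P')=\phi(P_0)$.
\end{lemma}

\subsection{Moves}
A \emph{state} is an element of $V^{t-1}$. For $y,y'\in V$, the \emph{$(y,y')$-move} from a state $A$ flips $(A,y)$ to get $B\in V^d$, and then flips $(B,y')$ to get a new state $A'$. The second flip is allowed because $d+1\le t$. Let $K_{y,y'}$ be the transition matrix of this move.

Suppose that $A$ is uniform. By Observation~\ref{obs} with $r=1$, both $B$ and $A'$ are uniform, and the tuples of the two flips have the distribution $\nu$ conditioned on one coordinate being $y$ and $y'$ respectively. In particular, $K_{y,y'}$ is doubly stochastic. Let $\bar K$ be the average of $K_{y,y'}$ over all $y,y'\in V$.

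\begin{lemma}\label{gap}
If $f:V^{t-1}\to\mathbb R$ has mean zero, then $\|\bar Kf\|_2\le(1-1/t)\|f\|_2$.
\end{lemma}

\begin{proof}
In this proof, norms are taken with respect to uniform measures. Let $(A,C)$ have distribution $\nu$, where $A\in V^{t-1}$ and $C\in V^{d+1}$. For $g:V^d\to\mathbb R$ and $1\le i\le d+1$, let $g_i(C)$ be the value of $g$ on $C$ with its $i$th entry removed. By the symmetry of $\nu$, the function $(Rg)(A):=\E[g_i(C)\mid A]$ does not depend on $i$, and $\bar K=RR^*$. Both $R$ and $R^*$ preserve means. So it suffices to show that $\|Rg\|_2^2\le\frac d{d+1}\|g\|_2^2$ when $g$ has mean zero.

Let $\bar g$ be the average of the $g_i$. Since $C$ is uniform, $\|Rg\|_2\le\|\bar g\|_2$. Take an orthonormal basis of the functions on $V$ that contains the constant $1$, and expand functions on $V^{d+1}$ in the product basis. The constant element occurs in no $g_i$. Any other element depends on some coordinate $i$ and so does not occur in that $g_i$. Each element therefore occurs in at most $d$ of the functions. By the Cauchy--Schwarz inequality,
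\[
\|\bar g\|_2^2\le\frac d{(d+1)^2}\sum_i\|g_i\|_2^2=\frac d{d+1}\|g\|_2^2.\qedhere
\]
\end{proof}

For tuples $T,T'$ of the same length, the \emph{$(T,T')$-move} consists of the moves $(T_1,T'_1)$, $(T_2,T'_2),\dots$ in turn.

\subsection{Proof of Lemma~\ref{abs}}
Put $a:=2t^2$, $q:=\lceil6t^2L\rceil$ and $m:=2(3q+1)$. Take independent random classes $\cC_i$ and $\cC'_i$ for $0\le i\le3q$. All have size $a$, except that $\cC_0$ has size $a-1$. Given the classes and a vertex $v$, we define $3q+1$ \emph{rounds}, each of which acts on a state.
\begin{itemize}
\item Round $0$ samples tokens $T$ from $\cC_0$ and $T'$ from $\cC'_0$, and makes the $((v,T),T')$-move.
\item Round $i\ge1$ tosses a fair coin. On heads it samples tokens $T$ from $\cC_i$ and $T'$ from $\cC'_i$, and makes the $(T,T')$-move. On tails it does nothing.
\end{itemize}
Divide rounds $1,\dots,3q$ into three \emph{segments} of $q$ consecutive rounds. Call the choice of classes \emph{mixing} if, for each segment, every entry of its transition matrix is $(1\pm1/n)n^{1-t}$.

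\begin{claim}\label{mix}
The classes are mixing with probability at least $1-3/n$.
\end{claim}

\begin{proof}
Round $i\ge1$ has transition matrix $(I+K_i)/2$, where $K_i$ is doubly stochastic and depends only on $\cC_i$ and $\cC'_i$. By (C2), $\E K_i=\bar K^a$. We now use the unnormalised Euclidean norm. For a fixed vector $f$ of mean zero, Lemma~\ref{gap} gives
\[
\E\big\|\tfrac12(I+K_i)f\big\|^2\le\tfrac12\|f\|^2+\tfrac12\langle f,\bar K^af\rangle\le\big(1-\tfrac1{2t}\big)\|f\|^2 .
\]
Let $M$ be the matrix of a segment. Fix a state $A'$ and let $f$ be its indicator minus $n^{1-t}$. The $K_i$ are independent and preserve the mean, so $\E\|Mf\|^2\le e^{-q/(2t)}\le n^{-3t}$. Hence $\|Mf\|\le n^{-t}$ with probability at least $1-n^{-t}$. Since $(Mf)(A)=M(A,A')-n^{1-t}$, a union bound over $A'$ and the three segments completes the proof.
\end{proof}

A \emph{walk for $v$} starts from a uniform state and performs rounds $0,\dots,3q$. It records the coins, the tokens and all flips. Its slots are the entries of the states and of the tuples $B$, together with the vertices $y$ and $y'$ of each move. A \emph{closed walk for $v$} is a walk conditioned to end at its initial state, with the initial and final slots identified.

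For $j\in\{1,2,3\}$, the \emph{$j$th arc} of a closed walk is what remains when the $j$th segment is removed, read cyclically from the end of that segment to its beginning. An \emph{open walk of type $j$} performs the rounds of this arc in the same order, starting from a uniform state and with no conditioning.

Suppose that the classes are mixing. Let $\gamma$ be a possible $j$th arc, from $A$ to $A'$, and let $M$ be the matrix of the $j$th segment. The probability that a walk is closed and has $j$th arc $\gamma$ equals $M(A',A)$ times the probability of $\gamma$ as an open walk. Since $M(A',A)=(1\pm1/n)n^{1-t}$, summing over $\gamma$ shows that a walk is closed with probability $(1\pm1/n)n^{1-t}$. Consequently
\begin{equation}\label{dominate}
\mathbb P(\text{the $j$th arc of the closed walk is }\gamma)\le2\,\mathbb P(\text{the open walk of type $j$ is }\gamma).
\end{equation}

Call an open or closed walk \emph{valid} if its slots hold different vertices, the tuple of every flip is an edge, and all its tokens are typical.

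\begin{claim}\label{gadgets}
We can choose sound classes, and a closed walk for each $v\in V$, so that all but $o(n)$ of these walks are valid and each vertex occurs in at most $L^2$ of them.
\end{claim}

\begin{proof}
Consider an open walk in which the classes are random and $v$ is uniform, and condition on its coins. Each class is used at most once. So by (C2), all the vertices $y$ and $y'$ are independent and uniform. A move then amounts to flipping $A$ to get $(y,B)$, and flipping $B$ to get $(y',A')$. These flips have $t-1$ and $d$ inputs, so the walk is a stationary run of a fresh procedure with $O(L)$ slots. By~\eqref{improper} and (C3), it is invalid with probability $O(L^{-7})$.

By Markov's inequality, (C3) and Claim~\ref{mix}, we can fix sound, mixing classes for which an open walk of each type, with $v$ uniform, is invalid with probability at most $L^{-6}$. Any two slots of a closed walk lie in a common arc, and each flip and each token lies in an arc. So an invalid closed walk has an invalid arc. Sample a closed walk for each $v$ independently. By~\eqref{dominate}, the expected number of invalid ones is at most $6n/L^6$. With high probability there are at most $n/L^5$.

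With the classes and $v$ fixed, condition on the coins of an open walk. Each slot other than the one holding $v$ is uniform. For entries of tokens this is (C1), and for the other slots it holds because every move starts from a uniform state. By~\eqref{dominate}, a given vertex $u\ne v$ occurs in the closed walk for $v$ with probability $O(L/n)$. Chernoff's bound now shows that with high probability no vertex occurs in more than $L^2$ of the walks.
\end{proof}

Let $V_0$ be the set of vertices with a valid walk. For $v\in V_0$ let $S(v)$ be the vertex set of its walk, so $v\in S(v)$ and $|S(v)|=O(L)$. Because the walk is closed, it gives two partitions.
\begin{itemize}
\item The \emph{on-partition} of $S(v)$ consists of the edges $(A,y,B)$ of the moves, and the tokens taken from the classes $\cC'_i$.
\item The \emph{off-partition} of $S(v)\setminus\{v\}$ consists of the edges $(B,y',A')$ of the moves, and the tokens taken from the classes $\cC_i$.
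\end{itemize}
Index the coordinates of $\Z^m$ by the classes. In each coordinate, let $\phi(v)$ be the number of tokens of that class in the on-partition minus the number in the off-partition. Then $\phi(v)\in\{-1,0,1\}^m$. Join distinct $u,v\in V_0$ in $G$ if $S(u)\cap S(v)\ne\emptyset$. By Claim~\ref{gadgets}, the degrees of $G$ are $O(L^3)$.

Now let $P$ and $P_0$ be as in the lemma. The sets $S(v)$ with $v\in P$ are disjoint. For $P'\subseteq P$, use the on-partition for each $v\in P'$ and the off-partition for each $v\in P\setminus P'$, and call the tokens that appear \emph{active}. The vector that counts the active tokens of each class equals $\phi(P')$ plus a vector independent of $P'$.

For each class in turn, apply Lemma~\ref{bank} to the tokens of that class in the walks of the vertices of $P$. Take $c$ to be the number of them that are active for $P_0$, and take $W$ to be the union of the sets $S(v)$, $v\in P$, and the banks chosen so far. This is allowed, as $|W|=O(|P|L^3)$. Let $Z$ be the union of the banks and the sets $S(v)\setminus\{v\}$, $v\in P$. Then $|Z|=O(|P|L^3)\le n/L^{25}$.

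If $\phi(P')=\phi(P_0)$, then each class has as many active tokens for $P'$ as for $P_0$. So each bank together with the active tokens of its class is matchable. The edges of the partitions cover the rest of $Z\cup P'$. \qed

\section{Proof of Theorem~\ref{gen}}\label{secproof}

Take $\eps$ from Lemma~\ref{almost}, and $m$, $V_0$, $\phi$ and $G$ from Lemma~\ref{abs}. Call a set \emph{separated} if it is a subset of $V_0$ that is independent in $G$. For a matching $I$ we write $V(I)$ for its vertex set and $\phi(I)$ for $\phi(V(I))$.

\subsection{A stock of edges}
Put $h:=\lceil n^{1-\eps/2}\rceil$. Choose disjoint families of edges $E_1,\dots,E_{h+1}$ in turn, each $E_i$ being maximal subject to the following conditions:
\begin{enumerate}[(i)]
\item $E_1\cup\dots\cup E_i$ is a matching whose vertex set is separated;
\item the vectors $\phi(I)$ with $I\subseteq E_i$ are all different.
\end{enumerate}
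By (ii) we have $2^{|E_i|}\le(2k|E_i|+1)^m$, and so $|E_i|\le L^2$. Obtain $V_1$ from $V_0$ by removing the vertices of all these edges and their neighbours in $G$. Then $|V_1|=(1-o(1))n$.

Call an edge \emph{good} if it is a separated subset of $V_1$. The \emph{length} of $z\in\Z^m$ is the least number of terms in an expression of $z$ as a sum of vectors $\pm\phi(e)$ with $e$ good, repetitions being allowed. It is infinite if there is no such expression. Let $E:=E_1\cup\dots\cup E_h$.

\begin{claim}\label{stock}
There is an $I_0\subseteq E$ such that, for every $z$ of length at most $n^{1-2\eps/3}$, some $I\subseteq E$ satisfies $\phi(I)=\phi(I_0)-z$.
\end{claim}

\begin{proof}
Adding a good edge $e$ to $E_{h+1}$ would preserve (i), so it would violate (ii). Hence $\phi(e)$ is a combination of the vectors $\phi(f)$, $f\in E_{h+1}$, with coefficients in $\{-1,0,1\}$. For the same reason, if $f\in E_{h+1}$ and $i\le h$, then $\phi(f)=\phi(I')-\phi(I'')$ for some $I',I''\subseteq E_i$.

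To each pair $(f,\sigma)\in E_{h+1}\times\{-1,1\}$ allot its own set of $\lfloor h/(2L^2)\rfloor\ge n^{1-2\eps/3}$ indices $i\le h$. For each such index fix $I_i,I'_i\subseteq E_i$ with $\phi(I'_i)-\phi(I_i)=\sigma\phi(f)$. Let $I_0$ be the union of the sets $I_i$. The vector $-z$ is an integer combination of the $\phi(f)$ with coefficients of absolute value at most $n^{1-2\eps/3}$. So we obtain $I$ from $I_0$ by replacing $I_i$ with $I'_i$ for suitable indices $i$.
\end{proof}

\subsection{Reducing a set of vertices}
The coordinates of $\nu$ are pairwise independent, so a sample from $\nu$ is a good edge with probability $1-o(1)$. Call $v$ \emph{nice} if this probability, conditional on the first coordinate being $v$, is at least $1-1/(10k)$. All but $o(n)$ vertices are nice, and nice vertices lie in $V_1$. Given the first coordinate, each other coordinate is uniform. This gives the following.
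\begin{itemize}
\item[($*$)] If $v$ is nice and $|W|\le n/(10k)$, then $v$ lies in a good edge whose other vertices are nice and avoid $W$.
\end{itemize}

Let $U$ be a set of nice vertices with $k+2d<|U|\le2k$. A \emph{reduct} of $U$ is a separated set $U'$ of $|U|-k$ nice vertices such that $\phi(U)-\phi(U')$ has length at most $4k+3$.

\begin{claim}\label{reduct}
For every such $U$ and every $W$ with $|W|\le n/(10k)$, there is a reduct of $U$ that avoids $W$.
\end{claim}

\begin{proof}
Write $U=\{y_1,\dots,y_{k+c}\}$, so that $2d+1\le c\le k$. By ($*$) there is a good edge $e^*$ consisting of nice vertices. Let $y'_1,\dots,y'_{2k}$ list each vertex of $e^*$ twice.

Start from a uniform state $A_0$ and make the $(y_i,y'_i)$-moves for $i=1,\dots,k+c$, obtaining states $A_1,\dots,A_{k+c}$. For $i=k+c+1,\dots,2k$ continue as follows: flip $A_{i-1}$ to get $B_i$, and flip $(B_i,y'_i)$ to get $A_i$. Each of these later steps shortens the tuple by one entry, and $A_{2k}$ has $t-1-(k-c)=c-d-1\ge d$ entries. So in each later step $A_{i-1}$ has at least $d+1$ entries and $B_i$ has at most $t-1$. Thus all the flips are defined, and by Observation~\ref{obs} every $A_i$ and $B_i$ is uniform.

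Let $e_i$ and $f_i$ be the tuples of the first and second flip in step $i$. Flip $A_0$ once more, independently, to get $C\in V^{d+1}$. Put $e_0:=(A_0,C)$ and $U':=(A_{2k},C)$, which has $c$ entries.

Each of the tuples $e_i$ and $f_i$ has either the distribution $\nu$, or the distribution $\nu$ conditioned on one coordinate being a given nice vertex. At most $4k$ are of the second kind. So all of them are good edges with probability at least $0.6-o(1)$.

The entries of $U'$ are uniform and pairwise independent. Indeed, $A_{2k}$ and $C$ are both uniform, and each entry of $C$ is uniform given $A_0$ and $A_{2k}$. So with probability at least $0.9-o(1)$ the entries of $U'$ are distinct and nice, form a separated set, and avoid $W$.

Fix an outcome with all these properties. Telescoping gives
\[
\sum_{i=1}^{2k}\big(\phi(e_i)-\phi(f_i)\big)=\phi(A_0)+\phi(U)-2\phi(e^*)-\phi(A_{2k}),
\]
and therefore
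\[
\phi(U)-\phi(U')=\sum_{i=1}^{2k}\big(\phi(e_i)-\phi(f_i)\big)+2\phi(e^*)-\phi(e_0).\qedhere
\]
\end{proof}

\subsection{The reservoir}

\begin{claim}\label{reservoir}
There is a separated set $R$ of at most $2n/L^{40}$ nice vertices such that
\begin{enumerate}[(a)]
\item for each nice vertex $v$, there are $h$ disjoint $(k-1)$-subsets of $R$ that form edges with $v$;
\item each set $U$ of nice vertices with $k+2d<|U|\le2k$ has $h$ disjoint reducts inside $R$.
\end{enumerate}
\end{claim}

\begin{proof}
Consider one of these $n^{O(1)}$ requirements. By ($*$) or Claim~\ref{reduct}, we can greedily find $\lceil n/L^9\rceil$ candidate sets for it that are separated, consist of nice vertices, and have disjoint closed neighbourhoods in $G$. Indeed, each candidate rules out only $O(L^8)$ vertices for the later ones.

Select each nice vertex independently with probability $p:=L^{-40}$, and let $R$ consist of the selected vertices with no selected neighbour in $G$. Each candidate lies in $R$ with probability at least $p^k(1-p)^{kL^4}\ge p^k/2$. For a fixed requirement these events are independent. The claim follows from Chernoff's bound and a union bound.
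\end{proof}

Using ($*$), greedily extend each vertex of $R$ to a good edge of nice vertices, each time avoiding $R$, the earlier edges, and the neighbours in $G$ of both. Only $O(|R|L^4)$ vertices need to be avoided. We obtain a matching $M_0$ of good edges that covers $R$, and whose vertex set is separated and consists of nice vertices.

Since $V(M_0)\subseteq V_1$, the set $P:=V(M_0)\cup V(E)$ is separated. Also $|P|\le n/L^{30}$. Let $Z$ be given by Lemma~\ref{abs} with $P_0:=V(I_0)$. We have the following absorbing property.
\begin{itemize}
\item[($**$)] If $S\subseteq V(M_0)$ and $\phi(S)$ has length at most $n^{1-2\eps/3}$, then $Z\cup V(E)\cup S$ is matchable.
\end{itemize}
To see this, apply Claim~\ref{stock} with $z=\phi(S)$ to get $I$. Then $\phi(S\cup V(I))=\phi(P_0)$, so $Z\cup S\cup V(I)$ is matchable. The edges of $E\setminus I$ cover what remains.

\subsection{Completing the matching}
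As $H$ is balanced, every vertex lies in an edge whose other vertices avoid any given set of $o(n)$ vertices. So we can greedily find a matching $M_1$ of size $o(n)$ in $V\setminus(P\cup Z)$ that covers all vertices of this set that are not nice. Apply Lemma~\ref{almost} to $V\setminus(P\cup Z\cup V(M_1))$. This gives a matching $M_2$ which misses at most $n^{1-\eps}$ of those vertices, all of them nice. By Claim~\ref{reservoir}(a), we can cover them greedily by a matching $M_3$ with at most $n^{1-\eps}$ edges whose other vertices lie in $R$.

Call an edge of $M_0$ \emph{broken} if it meets $V(M_3)$. The broken edges have at most $k^2n^{1-\eps}<h$ vertices in total. Let $U$ be the set of these vertices that are not covered by $M_3$. Let $M$ consist of $M_1$, $M_2$, $M_3$ and the unbroken edges of $M_0$. Then $V$ is the disjoint union of $V(M)$, $Z\cup V(E)$ and $U$. If $|U|\le k+2d$, we are done by ($**$) with $S=\emptyset$.

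Otherwise start with $U^*:=U$, and repeat the following while $|U^*|>k+2d$. Choose $\min\{|U^*|,2k\}$ vertices of $U^*$, including the reduct from the previous repetition if there was one. Replace them by one of their reducts that lies in $R$ and avoids the broken edges. Such a reduct exists by Claim~\ref{reservoir}(b).

Each repetition decreases $|U^*|$ by $k$. At the end $U^*=U_1\cup U'$, where $U_1\subseteq U$, the set $U'$ is the last reduct, and $|U_1\cup U'|\le k+2d$. The vector $\phi(U\setminus U_1)-\phi(U')$ has length $O(n^{1-\eps})$.

Remove from $M$ the edges of $M_0$ that meet $U'$, and let $F$ be their vertex set. These are at most $k$ unbroken good edges, and $U'\subseteq F$. Put
\[
S:=(U\setminus U_1)\cup(F\setminus U')\subseteq V(M_0).
\]
Then $\phi(S)=\phi(U\setminus U_1)-\phi(U')+\phi(F)$ has length $O(n^{1-\eps})$. By ($**$), the set $Z\cup V(E)\cup S$ is matchable. Together with the remaining edges of $M$, this gives a matching that misses only $U_1\cup U'$. \qed

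\section{Proof of Theorem~\ref{main}}\label{secmain}

Let $H$ be a $t$-$(n,k,\lambda)$ design on $V$. We define a random tuple $x\in V^k$. First sample $k$ independent uniform vertices, and keep only the partition of $\{1,\dots,k\}$ that records which of them are equal. Then choose a uniform edge of $H$, assign distinct vertices of it to the parts uniformly at random, and let $x_i$ be the vertex assigned to the part containing $i$.

The distribution of $x$ is symmetric. For $s\le t$, all $s$-sets lie in equally many edges, so any $s$ parts receive a uniform $s$-tuple of distinct vertices. Hence any $t$ coordinates of $x$ are independent and uniform. The partition is independent of $x_1$, so for every $v$
\begin{equation}\label{cond}
\mathbb P(x\text{ is an edge}\mid x_1=v)\ge1-k^2/n.
\end{equation}

Put $n':=n-|D|$. Obtain $x'$ from $x$ by replacing each entry that lies in $D$ with an independent uniform vertex of $V\setminus D$. The distribution of $x'$ is symmetric, and any $t$ of its coordinates are independent and uniform on $V\setminus D$. For $v\notin D$,
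\[
\mathbb P(x'\text{ is an edge}\mid x'_1=v)\ge\frac{n'}n\Big(1-\frac{k^2}n-\frac{k|D|}n\Big)\ge1-(\log n')^{-10}.
\]
So Theorem~\ref{gen} applies to $H-D$. It gives a matching missing at most $k+2d=3k-2t$ vertices. \qed

\section{Concluding remarks}

The constant in Theorem~\ref{gen} is best possible when $k=t+1$. Let $H$ consist of the zero-sum $k$-subsets of $\mathbb F_2^r$, where $r$ is large. Choose a zero-sum set $D$ of bounded size with $0\in D$ and $2^r-|D|\equiv2\pmod k$. A uniform zero-sum $k$-tuple is $t$-wise independent and satisfies~\eqref{cond} for all $v\ne0$. As in Section~\ref{secmain}, Theorem~\ref{gen} therefore applies to $H-D$. The vertices missed by a matching of $H-D$ sum to zero, and their number is $2$ modulo $k$. Two distinct vertices cannot sum to zero, so at least $k+2$ are missed. We do not know the best constant when $k\ge t+2$, or for Steiner systems with $t\ge3$. In particular, Corollary~\ref{cor} does not decide whether every large $S(3,4,n)$ with $4\mid n$ has a perfect matching.

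Our argument does not address Problem~\ref{prob} for $k\ge2t$. It relies throughout on the inequality $k-t\le t-1$, which ensures that each further vertex of a random edge through $k-t$ given vertices is still uniform. The statement itself fails for $(t,k)=(1,2)$, as a disjoint union of triangles shows.

\begin{thebibliography}{99}

\bibitem{AKS} N.~Alon, J.-H.~Kim and J.~Spencer. Nearly perfect matchings in regular simple hypergraphs. \emph{Israel J. Math.}, 100:171--187, 1997.

\bibitem{Bro} A.~E.~Brouwer. On the size of a maximum transversal in a Steiner triple system. \emph{Canad. J. Math.}, 33:1202--1204, 1981.

\bibitem{BH1} D.~Bryant and D.~Horsley. A second infinite family of Steiner triple systems without almost parallel classes. \emph{J. Combin. Theory Ser. A}, 120:1851--1854, 2013.

\bibitem{BH2} D.~Bryant and D.~Horsley. Steiner triple systems without parallel classes. \emph{SIAM J. Discrete Math.}, 29:693--696, 2015.

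\bibitem{EGJ} S.~Ehard, S.~Glock and F.~Joos. Pseudorandom hypergraph matchings. \emph{Combin. Probab. Comput.}, 29:868--885, 2020.

\bibitem{ER} P.~Erd\H os and A.~R\'enyi. Probabilistic methods in group theory. \emph{J. Analyse Math.}, 14:127--138, 1965.

\bibitem{GKLO} S.~Glock, D.~K\"uhn, A.~Lo and D.~Osthus. The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$. \emph{Mem. Amer. Math. Soc.}, 284, 2023.

\bibitem{GK} S.~Gould and T.~Kelly. Advancing the R\"odl nibble: new bounds on matchings and the list chromatic index of hypergraphs. arXiv:2511.11375.

\bibitem{Han} J.~Han. Decision problem for perfect matchings in dense $k$-uniform hypergraphs. \emph{Trans. Amer. Math. Soc.}, 369:5197--5218, 2017.

\bibitem{HT} J.~Han and A.~Treglown. The complexity of perfect matchings and packings in dense hypergraphs. \emph{J. Combin. Theory Ser. B}, 141:72--104, 2020.

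\bibitem{Jan} O.~Janzer. Rainbow Tur\'an number of even cycles, repeated patterns and blow-ups of cycles. \emph{Israel J. Math.}, 253:813--840, 2023.

\bibitem{KKMO} D.~Y.~Kang, D.~K\"uhn, A.~Methuku and D.~Osthus. New bounds on the size of nearly perfect matchings in almost regular hypergraphs. arXiv:2010.04183.

\bibitem{Kee} P.~Keevash. The existence of designs. arXiv:1401.3665.

\bibitem{KPSY} P.~Keevash, A.~Pokrovskiy, B.~Sudakov and L.~Yepremyan. New bounds for Ryser's conjecture and related problems. \emph{Trans. Amer. Math. Soc. Ser. B}, 9:288--321, 2022.

\bibitem{LP} C.~C.~Lindner and K.~T.~Phelps. A note on partial parallel classes in Steiner systems. \emph{Discrete Math.}, 24:109--112, 1978.

\bibitem{MonTrees} R.~Montgomery. Spanning trees in random graphs. \emph{Adv. Math.}, 356:106793, 2019.

\bibitem{Mon} R.~Montgomery. A proof of the Ryser--Brualdi--Stein conjecture for large even $n$. arXiv:2310.19779.

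\bibitem{MP} A.~M\"uyesser and A.~Pokrovskiy. A random Hall--Paige conjecture. arXiv:2204.09666.

\bibitem{Pip} N.~Pippenger. Superconcentrators. \emph{SIAM J. Comput.}, 6:298--304, 1977.

\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi. A Dirac-type theorem for 3-uniform hypergraphs. \emph{Combin. Probab. Comput.}, 15:229--251, 2006.

\bibitem{Val} L.~G.~Valiant. Graph-theoretic properties in computational complexity. \emph{J. Comput. System Sci.}, 13:278--285, 1976.

\bibitem{Vu} V.~H.~Vu. New bounds on nearly perfect matchings in hypergraphs: higher codegrees do help. \emph{Random Structures Algorithms}, 17:29--63, 2000.

\end{thebibliography}

\end{document}
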